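# Pinning down the Anderson transition in random-regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We locate the Anderson transition at the band center of an infinite random-regular graph with box disorder, analytically and with rigorous error bounds. For branching number $k=2$ we prove that there is exactly one transition, that it occurs at $W_c=18.16807\pm0.00003$, and that the localization length diverges with exponent exactly $\nu=1$. For every $k$, an elementary equation gives the largest critical disorder with an additive error below $0.3/k$. No simulation is used.

## Introduction

Strong disorder stops the diffusion of a quantum particle [1]. Tree-like lattices are a natural place to study this transition, since the Green function obeys a closed recursion on them [2] and their geometry resembles the Fock space of an interacting system [3]. The standard test case is the random-regular graph with branching number $k=2$, box disorder and energy $E=0$. Every scaling analysis of this model depends on the position of its critical point.

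That position is known only numerically. Pino [4] obtained $W_c=18.2\pm0.1$ and $\nu=1.00\pm0.02$ from a scaling collapse of the derivative of a fractal dimension. Numerical solutions of the stability problem of Ref. [2] gave $18.11\pm0.02$ [5] and $18.17\pm0.01$ [6]; see also Ref. [7]. The approximate formula of Ref. [8] gives $17.65$. The value $\nu=1$ on the localized side is an old prediction [9].

On the rigorous side, localization is known at strong disorder and extended states at weak disorder [10], where recent work gives much finer information [11]. Aizenman and Warzel [12] found almost complementary criteria for the two phases, the sharp delocalization criterion being proved for unbounded potentials. They left open whether the criteria meet along a single curve. The transition has been located asymptotically as $k\to\infty$ [13,14], for classes of densities that exclude the box. To our knowledge, no earlier theorem locates it or shows its uniqueness for the model of Ref. [4].

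Here we prove both facts, with an error bar 300 times smaller than that of Ref. [6]. The main step is an exact rewriting of the transfer operator in terms of Taylor coefficients. In this form it is a $2\times2$ matrix, up to corrections of order $W^{-4}$ that can be bounded by hand.

The Hamiltonian is
$$H=\sum_iV_i\,c_i^\dagger c_i+\sum_{\langle ij\rangle}\big(c_i^\dagger c_j+c_j^\dagger c_i\big)\tag{1}$$
on a random graph with $N$ sites of degree $k+1$. The $V_i$ are independent and uniform in $[-a,a]$, with $a=W/2$, and $\langle\cdot\rangle$ is the disorder average. We take $N\to\infty$ first, so the local spectral measures are those of the Bethe lattice. We call the model *metallic* (*localized*) if its spectrum is almost surely purely absolutely continuous (pure point) in some interval around $E=0$.

Let $G$ be the Green function of the rooted tree and $x_n$ a site at distance $n$ from the root. The localization length $\xi$ is defined by
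$$\varphi(E)=\lim_{s\uparrow1}\lim_{n\to\infty}\frac1n\ln\big\langle|G(0,x_n;E+i0)|^s\big\rangle,\qquad \frac1\xi=-\lim_{E\to0}\,[\varphi(E)+\ln k].\tag{2}$$
The function $\varphi$ exists for almost every $E$ [12]. Statements about real energies always disregard a null set.

**Theorem.** *Let $k=2$ and $W>0$, or let $k\ge3$ and $W\ge4k$.*

1. *There is a $W_c>8k$ such that the model is metallic for $W<W_c$ and localized for $W>W_c$.*
2. *The equation*
$$\Big(\frac Wk\Big)^2=(1-\delta)\Big[\frac{4W}k\ln\frac W2+(1+\delta)\frac{\pi^2}3\Big],\qquad\delta=\frac{4(k-1)}{W^2+4k},\tag{3}$$
*has a single root $W_*\ge4k$, and $|W_c-W_*|\le1220\,k(k-1)^2/W_*^4<0.3/k$.*
3. *The function $1/\xi$ extends analytically through $W_c$ and has a simple zero there. Thus $\xi\sim\xi_0/(W-W_c)$ and $\nu=1$.*
4. *For $k=2$, we have $18.16804<W_c<18.16810$ and $32<\xi_0<33$.*

## Transfer matrices

We first reduce the problem to one growth rate. We use two results of Ref. [12] (Propositions 2.2 and 2.6, which extend to the Bethe lattice by Sec. 2.5 there):

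- If $\operatorname{Im}G(x,x;E+i0)>0$ almost surely, for all $x$ and almost every $E$ in an interval, the spectrum there is purely absolutely continuous.
- If $\operatorname{ess\,sup}\varphi<-\ln k$ on an interval, the spectrum there is pure point.

The Green function $\Gamma_x$ at the root of the subtree below $x$ obeys
$$\Gamma_x=\Big(V_x-z-\sum_{y\text{ child of }x}\Gamma_y\Big)^{-1}.\tag{4}$$
At $z=E+i0$, the probability that $\Gamma$ is real equals its own $k$th power, so it is $0$ or $1$.

As in Refs. [5,15], we introduce the real variable $\tilde\Gamma=\operatorname{Re}\Gamma+\mathcal C\operatorname{Im}\Gamma$, where $\mathcal C$ is an independent standard Cauchy variable. Cauchy laws are covariant under real Möbius maps. Hence $\tilde\Gamma$ has the law of $1/(V-Z)$ with $Z$ real and independent of $V$, and
$$\text{the density of }\tilde\Gamma\text{ at }u\text{ is at most }1/(2au^2).\tag{5}$$

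Let $r$ be the density of $U=V-E-\tilde\Gamma_1-\dots-\tilde\Gamma_{k-1}$, with independent terms. By (5), $r\le Cw^2$, where $w(x)=(1+x^2)^{-1/2}$ and $C$ is uniform for bounded $E$. Define
$$M=\begin{pmatrix}U&-1\\1&0\end{pmatrix},\qquad\Pi_n=M_1\cdots M_n,\qquad\lambda_E=\lim_n\big\langle\|\Pi_n\|^{-1}\big\rangle^{1/n},$$
with independent factors. By supermultiplicativity, the limit exists and is a supremum. The associated transfer operator, which goes back to Ref. [2], is
$$Tf(x)=\int r(x+u)\,Jf(u)\,du,\qquad Jf(u)=\frac{f(1/u)}{|u|}.$$
On $L^2(\mathbb R)$, with scalar product $(\cdot,\cdot)$, $J$ is a unitary involution, $JT$ is symmetric, and $Jw=w$.

**Lemma 1.**

*(a) $\lambda_E=\lim_n(w,T^nw)^{1/n}$. This number is continuous under weak convergence of densities obeying $r\le Cw^2$.*

*(b) $\varphi(E)\le\ln\lambda_E$, with equality if $\Gamma$ is real.*

*(c) If $|E|<a$ and $k\lambda_E>1$, then $\operatorname{Im}\Gamma>0$ almost surely.*

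Part (c) is the form of the resonance criterion of Ref. [12] that we need for the box. Comparing quantiles of $\operatorname{Im}\Gamma$ is an idea from Refs. [12,16].

*Proof.* (a) We have $T^nw(x)=\langle\|\Pi_n(1,x)\|^{-1}\rangle$. Therefore $(w,T^nw)=\pi\langle\Xi(\Pi_n)\rangle$, where $\Xi(\Pi)$ is the mean of $\|\Pi v\|^{-1}$ over unit vectors $v$. The singular values of $\Pi$ are $\|\Pi\|^{\pm1}$, so $\|\Pi\|^{-1}\le\Xi(\Pi)\le C_s\|\Pi\|^{-s}$ for every $s<1$. Jensen's inequality gives the first claim.

Next, $T^2f(x)=\int K(x,y)Jf(y)\,dy$ with
$$K(x,y)=\int r(x+u)\,r(y+1/u)\,\frac{du}{|u|}\le Cw(x)w(y).\tag{6}$$
Indeed, on $|u|\ge1$ the second factor is at most $Cw(y)$, and the rest integrates to at most $Cw(x)$. The region $|u|\le1$ follows from $u\to1/u$.

The submultiplicative sequence $\beta_n=\sup_{\|v\|=1}\langle\|\Pi_nv\|^{-1}\rangle$ thus satisfies $\langle\Xi(\Pi_{n+2})\rangle\le\beta_{n+2}\le C\langle\Xi(\Pi_n)\rangle$. It follows that
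$$\lambda_E=\lim_n\beta_n^{1/n}=\inf_n\,[C\langle\Xi(\Pi_n)\rangle]^{1/(n+2)}.$$
So $\lambda_E$ is both a supremum and an infimum of continuous functions of $r$.

(b) Up to a sign, $G(0,x_n)$ is the product of the $\Gamma$'s along the path. For real $\Gamma$, Eq. (4) shows that its inverse is, up to a sign, the first component of $\Pi_{n+1}(1,\Gamma)$, with $\Gamma$ independent of $\Pi_{n+1}$. Also $\langle|Uv_1-v_2|^{-s}\rangle\le C_s\|v\|^{-s}$. Hence
$$C^{-1}\langle\|\Pi_{n+1}\|^{-1}\rangle\le\langle|G(0,x_n)|^s\rangle\le C_s\beta_n^s .$$
For nonreal $\Gamma$, $1/G$ is affine in each $\Gamma$ attached to the path and has no zero when they lie in the upper half-plane. For $\operatorname{Im}p\le0$ and $s<1$, the function $|\Gamma-p|^{-s}$ is bounded by its Poisson integral. Replacing these variables one at a time by $\tilde\Gamma$ can therefore only increase $\langle|G|^s\rangle$, and the upper bound persists.

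(c) Suppose that $\Gamma$ is real, and let $\gamma$ be in its support. By (4), the support also contains $\gamma'=1/(h-k\gamma)$ for $|h|<a-|E|$, $h\ne k\gamma$. It then contains $-1/(k\gamma')=\gamma-h/k$. So the support is $\mathbb R$, and $r$ is positive and continuous.

The map $(U_1,U_2,U_3)\mapsto\Pi_3$ is a diffeomorphism from $\{U_2\ne0\}$ onto the elements of $SL_2(\mathbb R)$ with nonzero lower right entry. By convolution, $\Pi_6$ has a positive, lower semicontinuous density on the group. Thus $\Pi_6v$ has a density bounded below on the annulus $\frac14\le\|u\|\le\frac12$, uniformly in the unit vector $v$.

The part of this annulus where $\|\Pi u\|<1$ has area at least $C^{-1}\|\Pi\|^{-1}$. Since $k\lambda_E>1$, we can fix $n$ such that, for every unit $v$,
$$\mathbb P(\|\Pi_nv\|<1)\ge C^{-1}\langle\|\Pi_{n-6}\|^{-1}\rangle\ge2k^{-n}.\tag{7}$$

At $z=E+i\eta$, put $I_x=\operatorname{Im}\Gamma_x/(1+|\Gamma_x|^2)$. For $x$ at depth $n$, let $\Pi^x$ be the product of the real matrices along the path above $x$, and let $v_x$ be the unit vector along $(1,\Gamma_x(E+i0))$. Iterating $\operatorname{Im}\Gamma_{\rm parent}\ge|\Gamma_{\rm parent}|^2\operatorname{Im}\Gamma_{\rm child}$ gives
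$$\liminf_{\eta\to0}I_0/I_x\ge\|\Pi^xv_x\|^{-2}.$$
The $k^n$ variables $I_x$ are independent and have the law of $I_0$. This law has no atoms, since $I_0$ is a nonconstant rational function of $V_0$. Fix $0<p<k^{-2n}$ and choose $\iota_\eta$ with $\mathbb P(I_0>\iota_\eta)=p$.

The matrix $\Pi^x$ is independent of the subtree below $x$. By (7), each event $\{I_x>\iota_\eta,\ \|\Pi^xv_x\|<1\}$ has probability at least $2pk^{-n}$. Up to probability $o(1)$, each of them implies $I_0>\iota_\eta$. Inclusion–exclusion gives $p\ge2p-k^{2n}p^2-o(1)$ as $\eta\to0$, a contradiction. ∎

## Expansion of the transfer operator

We now compute $\lambda=\lim_{E\to0}\lambda_E$ for $a\ge2k$. To control derivatives, we allow complex $a$ in $D=\{|a|\ge2k,\ |\arg a|\le\frac14\}$. Put
$$\epsilon=a^{-2},\qquad\kappa=4\ln a,\qquad t=2(k-1)|\epsilon|,\qquad\sigma=2k|\epsilon|,\qquad\rho=\frac1{1-t}.$$
On $D$ we have
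$$|\epsilon|\le t/2,\qquad\sigma\le2t,\qquad t\le\tfrac18,\qquad|\kappa|\ge5.54,\qquad t|\kappa|\le1.$$

We use the Earle–Hamilton theorem [17] twice. It states that a holomorphic map from an open ball of a complex Banach space into a smaller concentric ball has a unique fixed point, which attracts every orbit. By Vitali's theorem, the fixed point depends holomorphically on holomorphic parameters.

For real $a$, set $b=-i\Gamma(z)/a$ and $\zeta=-iz/a$. Then (4) reads $b=\epsilon/(iV/a+c)$, with $c=\zeta+b_1+\dots+b_k$. Averaging over $V$ gives, for $m_n=\langle b^n\rangle$,
$$m_n=\epsilon^n\langle u_n(c)\rangle,\qquad u_1=\frac\pi2-\arctan c,\qquad u_n=\frac{(c-i)^{1-n}-(c+i)^{1-n}}{2i(n-1)}\quad(n\ge2).\tag{8}$$
The next lemma is in the spirit of strong-disorder analyticity results for the density of states [18].

**Lemma 2.** *As $z\to0$, the $m_n$ converge to real limits. These extend holomorphically to $D$ and satisfy $|m_n|\le(2|\epsilon|)^n$. They solve (8) at $\zeta=0$, with $u_n$ expanded in its Taylor series.*

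*Proof.* The $u_n$ are holomorphic in the simply connected domain $\Omega=\{\operatorname{Re}c>0\}\cup\{|c|<1\}$. Suppose that a random $c$ lies in a compact subset of $\Omega$ and that $|\langle c^j\rangle|\le q^j$ with $q<1$. Then every function holomorphic in $\Omega$ may be averaged term by term. This is clear for polynomials and follows in general from Runge's theorem.

Regard the Taylor-expanded Eq. (8) as a map on the open unit ball of the norm $\sup_n|m_n|(2|\epsilon|)^{-n}$, with $|\zeta|<0.05$. On this ball $|\langle c^j\rangle|\le0.3^j$. The image therefore satisfies $|m_1|\le1.89|\epsilon|$ and $|m_n|\le0.7^{1-n}|\epsilon|^n$ for $n\ge2$, and Earle–Hamilton applies.

For real $a$ and $\operatorname{Im}z>0$, the first paragraph shows that the orbit of $0$ consists of the moments of finite trees. These converge to the moments of the infinite tree. Finally, the fixed point is holomorphic in $\zeta$, and for real $a$ and $\zeta=0$ the map preserves real sequences. ∎

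For $p\ge0$ we have $\langle e^{ip\tilde\Gamma/a}\rangle=\sum_n(-p)^nm_n/n!$. So $\tilde\Gamma$ has an even limiting law as $z\to0$. By Lemma 1(a), $\lambda$ exists and is the growth rate for the limiting density $r$, which we use from now on.

Write $r(ax)=R_0(x)/(2a)$. In the rescaled variable $x$, the operator $2aT$ becomes
$$\mathcal TF(x)=\int R_0(x+u)\,F(\epsilon/u)\,\frac{du}{|u|}.\tag{9}$$
We also need convolution with the finite part of $1/|u|$,
$$PF(x)=\int\big[F(x+u)-F(x)\mathbf 1_{|u|<1}\big]\frac{du}{|u|}.$$
Its Fourier multiplier is $\hat P(p)=-2(\ln|p|+\gamma_{\rm E})$, where $\gamma_{\rm E}$ is Euler's constant. The functions $R_j=P^jR_0$ lie in $L^2$.

By Fourier inversion, $R_j(x)$ is the $L^2$ limit as $z\to0$ of $\operatorname{Re}\langle Q_j(c'+ix)\rangle$. Here $c'=b_1+\dots+b_{k-1}$ and
$$Q_j(c)=\frac2\pi\int_0^\infty\frac{\sin p}p\,\hat P(p)^j\,e^{-pc}\,dp .$$
These integrals follow by differentiating $\int_0^\infty p^{\theta-1}e^{-pc}\sin p\,dp$ at $\theta=0$. For real $c$ and $L=\ln(1+ic)$,
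$$\begin{aligned}
Q_0&=1-\tfrac2\pi\operatorname{Im}L&&=1-\tfrac2\pi c+\tfrac2{3\pi}c^3+\dots,\\
Q_1&=2\operatorname{Re}L-\tfrac2\pi\operatorname{Im}L^2&&=c^2-\tfrac2\pi c^3+\dots,\\
Q_2&=\tfrac{\pi^2}3+\tfrac{2\pi}3\operatorname{Im}L+4\operatorname{Re}L^2-\tfrac8{3\pi}\operatorname{Im}L^3&&=\tfrac{\pi^2}3+\tfrac{2\pi}3c-4c^2+\big(\tfrac8{3\pi}-\tfrac{2\pi}9\big)c^3+\dots
\end{aligned}\tag{10}$$
They extend holomorphically to $\Omega$. Let $\mathcal H_n$ be the harmonic numbers, with $\mathcal H_0=0$. The coefficient of $c^n$ in $L^j$ has modulus at most $j\mathcal H_{n-1}^{j-1}/n$. The Taylor coefficients $Q_{j,n}$ are therefore bounded by $1,1,4$ for $j=0,1,2$.

Averaging term by term as in Lemma 2, with $|\langle c'^{\,l}\rangle|\le t^l$, we find for $|x|<7/8$
$$R_j(x)=\sum_nR_{j,n}x^{2n},\qquad R_{j,n}=(-1)^n\sum_l\binom{2n+l}{l}Q_{j,2n+l}\,\langle c'^{\,l}\rangle .\tag{11}$$
This formula defines $R_{j,n}$ on all of $D$. For $n\ge1$ it gives
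$$|R_{0,n}|\le\tfrac{2t}\pi\rho^{2n+1},\qquad|R_{1,n}|\le\rho^{2n+1},\qquad|R_{2,n}|\le4\rho^{2n+1}.\tag{12}$$

Write $A_j=R_{j,0}$, and note that $\delta=(k-1)\epsilon/(1+k\epsilon)$. Equation (8) gives $|(1+k\epsilon)m_1-\pi\epsilon/2|\le0.36|\epsilon|\sigma^3$, so $|\langle c'\rangle-\pi\delta/2|\le1.44\,t^4$. From (10) and (11),
$$|A_0-1+\delta|\le t^3/3,\qquad|A_1|\le1.15\,t^2,\qquad|A_2-(1+\delta)\pi^2/3|\le4.7\,t^2.\tag{13}$$
In particular $|A_0-1|\le0.08$, $|A_1|\le0.018$ and $|A_2|\le3.63$.

The operator (9) involves $F$ on the whole line. The next identity shows that the Taylor coefficients of $F$ and $PF$ at the origin carry all the information needed.

**Lemma 3.** *Let $F,S\in L^2$, with $F$ even, be given by convergent power series on $|x|<r_F$ and $|x|<r_S$, where $0<\epsilon<r_Fr_S$. Let $f_n,g_n,s_n,\tilde s_n$ be the coefficients of $x^{2n}$ in $F,PF,S,PS$. Then*
$$\int S(u)F(\epsilon/u)\frac{du}{|u|}=\sum_{n\ge0}\epsilon^{2n}(\tilde s_nf_n+s_nh_n),\qquad h_n=g_n+(\kappa+4\mathcal H_{2n})f_n .$$

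*Proof.* For $0<y<r_S$,
$$\int_{|u|>y}\frac{S(u)\,du}{|u|^{2n+1}}=\tilde s_n+2\mathcal H_{2n}s_n-2s_n\ln y-\sum_{j\ne n}\frac{s_j\,y^{2j-2n}}{j-n}.\tag{14}$$
The dependence on $y$ is checked by differentiation. To find the constant, split $S$ with a smooth cutoff. For the part vanishing near $0$, expand $1/|u-x|$ in $PS(x)$. For the smooth part, integrate by parts $2n$ times. The boundary terms contribute the constant $2s_n(1+\frac12+\dots+\frac1{2n})$.

Choose $y<r_S$ and $y'<r_F$ with $yy'=\epsilon$. On $|u|>y$, expand $F(\epsilon/u)$ and use (14). On $|u|<y$, substitute $u\to\epsilon/u$ and exchange the roles of $F$ and $S$. The two double sums are $\mp\sum_{j\ne n}f_ns_j\,y'^{\,2n}y^{2j}/(j-n)$. They converge absolutely and cancel. The logarithms combine into $-2\ln\epsilon=\kappa$. ∎

Apply the lemma with $S=R_0(x+\cdot)$ and $S=R_1(x+\cdot)$, for $|x|<r_F=\frac12$ and $r_S=\frac38$. Since $P$ commutes with convolutions, the coefficients of $\mathcal TF$ and $P\mathcal TF$ are exactly
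$$\begin{pmatrix}f'_l\\g'_l\end{pmatrix}=\sum_{n\ge0}\epsilon^{2n}\binom{2l+2n}{2n}\begin{pmatrix}R_{1,l+n}&R_{0,l+n}\\R_{2,l+n}&R_{1,l+n}\end{pmatrix}\begin{pmatrix}f_n\\h_n\end{pmatrix}.\tag{15}$$

**Lemma 4.** *There is a holomorphic function $\Lambda$ on $D$ with $|\Lambda|\ge0.74|\kappa|$, such that $\lambda=\Lambda/(2a)$ for real $a$ and*
$$\Delta:=\Lambda-(1-\delta)\kappa-\frac{(1-\delta^2)\pi^2}{3\Lambda}\quad\text{satisfies}\quad|\Delta|\le8t^2=\frac{32(k-1)^2}{|a|^4}.\tag{16}$$

*Proof.* Fix $f_0=1$ and consider the open ball of the weighted supremum norm with radii $1$ for $g_0$, $4^{n-1}$ for $f_n$ and $6\cdot4^{n-1}$ for $g_n$, $n\ge1$. On it, $|h_0|\le|\kappa|+1$ and $|h_n|\le4^{n-1}(|\kappa|+8+4n)$.

Write the row $l=0$ of (15) as
$$f_0'=A_1+A_0h_0+e_0,\qquad g_0'=A_2+A_1h_0+e_1,\tag{17}$$
where $e_0,e_1$ collect the terms $n\ge1$. From (12) and $4\rho^2|\epsilon|^2\le1/49$,
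$$|e_0|\le1.53|\epsilon|^2\big[1+\tfrac{2t}\pi(|\kappa|+12.1)\big]\le4|\epsilon|^2,\qquad|e_1|\le1.53|\epsilon|^2(|\kappa|+16.1)\le6|\kappa||\epsilon|^2 .$$
Hence $|f_0'|\ge0.74|\kappa|$ and $|g_0'|\le0.71|\kappa|$.

For $l\ge1$, use $\rho^{2l+1}\le1.5\cdot4^{l-1}$ in the term $n=0$, and $\binom{2l+2n}{2n}\le(7/4)^{2l}(7/3)^{2n}$ in the others. This gives
$$\begin{aligned}
4^{1-l}|f_l'|&\le1.5\,[1+0.08(|\kappa|+1)]+\tfrac87\sum_{n\ge1}9^{-n}[1+0.08(|\kappa|+8+4n)]\le0.48|\kappa|,\\
4^{1-l}|g_l'|&\le1.5\,(|\kappa|+5)+\tfrac87\sum_{n\ge1}9^{-n}(|\kappa|+12+4n)\le3.5|\kappa| .
\end{aligned}$$
After division by $f_0'$, the map (15) thus sends the ball into a smaller one. Let $\Lambda$ be the value of $f_0'$ at its Earle–Hamilton fixed point.

Take $a$ real and $\chi=\mathbf 1_{[-1,1]}$. Near $0$ we have $P\chi=\ln(1-x^2)$, so the coefficients of $\chi$ lie in the ball. Therefore $\mathcal T^{n+1}\chi(0)/\mathcal T^n\chi(0)\to\Lambda$.

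By (12), $R_0>0.8$ on $[-\frac12,\frac12]$. So $r$ is bounded below on $[-2,2]$, and $T\chi\ge C^{-1}w$. Together with the symmetry of $JT$ and Eq. (6), this yields
$$C^{-1}(w,T^nw)\le T^{n+3}\mathbf 1_{[-a,a]}(0)\le C\,(w,T^{n+1}w).$$
Lemma 1(a) now gives $\lambda=\Lambda/(2a)$.

At the fixed point $h_0=\kappa+g_0'/\Lambda$, and (17) gives
$$\Delta=\kappa(A_0-1+\delta)+\frac{A_0A_2-(1-\delta^2)\pi^2/3}\Lambda+A_1\Big(1+\frac{A_0h_0}\Lambda\Big)+e_0+\frac{A_0e_1}\Lambda .\tag{18}$$
By (13) and the bounds above, the five terms are at most $0.34$, $1.28$, $3.14$, $1$ and $2.19$ times $t^2$. ∎

## Critical disorder and exponent

By Lemma 1 and the two criteria of Ref. [12], the model is metallic if $\Lambda>2a/k$ and localized if $\Lambda<2a/k$. In the second case $\Gamma$ is real near $E=0$, so
$$1/\xi=\ln\frac{2a}{k\Lambda}.\tag{19}$$
Define
$$\Phi(a)=\frac{2a}k-(1-\delta)\kappa-\frac{(1-\delta^2)\pi^2k}{6a},$$
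so that (3) reads $\Phi=0$. From (16),
$$\Phi-\Delta=\Big(\frac{2a}k-\Lambda\Big)\Big[1+\frac{(1-\delta^2)\pi^2k}{6a\Lambda}\Big].\tag{20}$$
The square bracket is positive, so the sign of $\Phi-\Delta$ decides the phase.

For $y=a/k\in[2,4]$, we have $\delta\le1/(4y^2)$, $\kappa\ge4\ln2y$ and $|\Delta|\le2/y^4$. Hence
$$\Phi+|\Delta|\le[2y-4\ln2y]+\frac1y\Big[\frac{\ln2y}y+\frac2{y^3}-1.6\Big]<0,$$
as both brackets are negative.

For $a\ge4k$, the bounds $|\delta'|\le2\delta/a$ and $\delta\kappa\le(\ln a)/a\le0.26$ give
$$\Phi'\ge\frac2k-\frac{4+2\delta\kappa}a\ge\frac{0.87}k .$$
Cauchy's estimate on a disc of radius $a/5$ gives $|\Delta'|\le391(k-1)^2/a^5\le0.03/k$. Thus
$$(\Phi-\Delta)'\ge0.84/k\qquad(a\ge4k).\tag{21}$$

It follows that $\Phi-\Delta$ and $\Phi$ each have exactly one zero in $a\ge2k$. Call them $a_c$ and $a_*$. Both are simple and exceed $4k$, and $|a_c-a_*|\le k|\Delta(a_*)|/0.84$. With (16), (19) and (20), this proves parts 1–3 of the theorem for $W\ge4k$. For example, part 2 gives $W_c=34.956\pm0.011$ for $k=3$ and $W_c=53.288\pm0.006$ for $k=4$.

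Now let $k=2$. Direct evaluation gives
$$\Phi(9.084)=9.084-8.7216317-0.3621100=2.583\times10^{-4},\tag{22}$$
with rounding error below $10^{-7}$. By (16) and (21), $|a_c-9.084|<0.012$. On this interval,
$$\begin{gathered}
1.460<10^4\epsilon^2<1.477,\qquad\kappa=8.826\pm0.006,\qquad\delta=0.01183\pm0.00004,\\
1/a=0.1101\pm0.0002,\qquad\sigma<0.0487,\qquad\rho<1.025,\qquad\Phi'=0.5823\pm0.001 .
\end{gathered}$$
Here and below, $\pm$ denotes a rigorous bound. We evaluate (18) at $a=a_c$, where $\Lambda=a$, in three steps.

*Moments.* Since $u_2=1/(1+c^2)$ and $u_3=c/(1+c^2)^2$, Lemma 2 gives
$$m_2=(1\pm0.0024)\epsilon^2,\qquad|m_3|\le0.0006\,\epsilon^2,\qquad\sum_{n\ge4}|m_n|\le0.0025\,\epsilon^2 .$$
Then $|\langle c^3\rangle|=|2m_3+6m_1m_2|\le0.15\,\epsilon^2$, and (8) yields $m_1=\pi\delta/2\pm0.0007\,\epsilon^2$.

*Matrix elements.* Inserting these moments in (11),
$$\begin{gathered}
A_0=1-\delta\pm0.001\,\epsilon^2,\qquad A_1=(1\pm0.006)\epsilon^2,\qquad A_2=(1+\delta)\tfrac{\pi^2}3-(4\pm0.03)\epsilon^2,\\
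R_{0,1}=-0.0118\pm0.0001,\qquad R_{1,1}=-0.9645\pm0.002,\qquad R_{2,1}=3.992\pm0.005 .
\end{gathered}$$

*Fixed point.* Equation (17) gives $h_0/\Lambda=1.0120\pm0.0002$. Bounding the terms $n\ge1$ by (12) and the radii of the ball, the row $l=1$ of (15) reads
$$\Lambda f_1=R_{1,1}+R_{0,1}h_0\pm0.0014,\qquad\Lambda g_1=R_{2,1}+R_{1,1}h_0\pm0.026 .$$
So $f_1=-0.1181\pm0.001$, $g_1=-0.5366\pm0.007$ and $h_1=g_1+(\kappa+6)f_1=-2.288\pm0.024$. Bounding the terms $n\ge2$ of the row $l=0$ in the same way,
$$\begin{aligned}
e_0/\epsilon^2&=R_{1,1}f_1+R_{0,1}h_1\pm0.001=0.141\pm0.003,\\
e_1/\epsilon^2&=R_{2,1}f_1+R_{1,1}h_1\pm0.02=1.735\pm0.055 .
\end{aligned}$$

In units of $\epsilon^2$, the five terms of (18) are therefore
$$0\pm0.009,\quad-0.435\pm0.005,\quad2\pm0.013,\quad0.141\pm0.003,\quad0.189\pm0.007 .$$
Their sum is $1.895\pm0.037$. Hence $\Phi(a_c)=\Delta(a_c)$ lies between $2.71\times10^{-4}$ and $2.86\times10^{-4}$. Subtracting (22) and dividing by $\Phi'$,
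$$2.1\times10^{-5}<a_c-9.084<4.8\times10^{-5}.$$
This gives the stated interval for $W_c=2a_c$.

Finally, the square bracket in (20) equals $1.0399\pm0.0001$ at $a_c$, and $|\Delta'(a_c)|\le0.0064$. By (19), $\xi_0$ is $W_c$ times this bracket divided by $\Phi'-\Delta'$. So $32<\xi_0<33$, which proves part 4.

## The metal at weak and moderate disorder

It remains to exclude further transitions for $k=2$ and $0<a\le4$. By Lemma 1(c), it suffices to show that $2\lambda_E>1$ for small $|E|$.

*The range $a\le1.72$.* We build a decaying solution of $H\psi=E\psi$ on the rooted tree, with $\psi_0=1$. The equation at $x$ only fixes the sum of $\psi$ over the two children of $x$. This sum is $S_x=(E-V_x)\psi_x-\psi_{x^-}$, where $x^-$ is the parent and the last term is absent at the root.

We give the fraction $\alpha=3/5$ of $S_x$ to the child with smaller $|V|$, and $\alpha=2/5$ to the other. For a child $y$,
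$$\psi_y=\alpha_yS_x,\qquad S_y=(E-V_y)\alpha_yS_x-\psi_x .$$
The second and fourth moments of $V$ are $a^2/6$ and $a^4/15$ for the first child, and $a^2/2$ and $a^4/3$ for the second.

Let $B_1,B_2,B_3$ be the averaged sums of $S^4$, $S^2\psi^2$, $\psi^4$ over one generation. At $E=0$ the terms odd in $V_y$ vanish, and the next generation obeys
$$B_1'\le0.01718\,a^4B_1+0.84\,a^2B_2+2B_3,\qquad B_2'=0.0344\,a^2B_1+0.52\,B_2,\qquad B_3'=0.1552\,B_1 .$$
This nonnegative matrix has spectral radius below $1$ when
$$\Big(0.01718+\frac{0.84\times0.0344}{0.48}\Big)a^4+0.3104<1,$$
which holds for $a\le1.72$.

The five quartic moments of $(S,\psi)$ are dominated by $B_1+B_3$ and obey a linear recursion that is continuous in $E$. So for small $|E|$ there is a $\theta<1$ with $\langle\sum_{|x|=n}\psi_x^4\rangle\le C\theta^{4n}$. With probability at least $\frac12$, we then have $|\psi|\le C\theta^n$ on generations $n-1$ and $n$.

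Summation by parts in $(H-E)G=\delta_0$ gives
$$1=\sum_{|x|=n}\big[\psi_{x^-}G(0,x)-\psi_xG(0,x^-)\big].$$
On the event above, the sum of $|G(0,x)|^s$ over these two generations is thus at least $C^{-1}\theta^{-ns}$, for $s<1$. So $\varphi(E)+\ln2\ge-\ln\theta>0$, and Lemma 1(b) gives $2\lambda_E>1$.

*The range $1.72\le a\le4$.* We use a positive test function, as in Ref. [13]. Take $w_0(x)=1/\max(1,|x|)$, which is comparable to $w$ and satisfies $Jw_0=w_0$. Then
$$Tw_0(x)=\langle\omega(x+E+\tilde\Gamma)\rangle,\qquad\omega(y)=\langle w_0(V-y)\rangle .$$
Since $2a\,\omega'(y)=w_0(a+y)-w_0(a-y)$, the even function $\omega$ decreases for $y\ge0$ and is concave on $[0,a+1]$. For $y\ge a+1$, Jensen's inequality gives $\omega(y)\ge1/y$. Consequently, if $\omega(d)\ge1/d$ for some $d\in(1,a]$, then $\omega(y)\ge1/\max(|y|,d)$ for all $y$.

Put $x'=x+E$ and $\mu=\max(1,|x'|)$. By (5), $\mathbb P(|x'+\tilde\Gamma|>\mu y)\le y/[a(y^2-1)]$ for $y>1$. Hence
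$$\frac{Tw_0(x)}{w_0(x')}\ge\int_d^\infty\mathbb P(|x'+\tilde\Gamma|\le\mu y)\frac{dy}{y^2}\ge\frac1d+\frac1{2a}\ln\Big(1-\frac1{d^2}\Big)=:\Theta .$$
Since $w_0(x')\ge w_0(x)/(1+|E|)$, Lemma 1(a) gives $\lambda_E\ge\Theta/(1+|E|)$.

The quantity $2a[\omega(d)-1/d]=\int_0^{a+d}w_0+\int_0^{a-d}w_0-2a/d$ is concave in $a\ge d$, and $\Theta$ increases with $a$. It is therefore enough to check endpoints. The table lists lower bounds.

| Range of $a$ | $d$ | $2a[\omega(d)-1/d]$ at the two ends | $\Theta$ at the left end |
|---|---|---|---|
| $[1.72,\,2]$ | $1.43$ | $0.031,\ 0.005$ | $0.504$ |
| $[2,\,3]$ | $1.55$ | $0.136,\ 0.015$ | $0.510$ |
| $[3,\,4]$ | $1.76$ | $0.366,\ 0.011$ | $0.503$ |

In each row $\Theta>\frac12$. This completes the proof of the theorem. ∎

## Conclusions

At the band center, the random-regular graph with $k=2$ and box disorder has a single Anderson transition, at $W_c=18.16807\pm0.00003$. This value lies within the error bars of Refs. [4,6] and outside that of Ref. [5]. The localization length diverges as $\xi_0/(W-W_c)$ with $32<\xi_0<33$. For general $k$, Eq. (3) gives the critical disorder with an additive error that vanishes at large connectivity. For $k\ge3$ we have not treated the range $W<4k$.

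Our exponent $\nu=1$ has the value fitted in Ref. [4], but it refers to the localized side of the infinite graph. The theorem makes no statement about the correlation volume of the metal, the fractal dimensions at finite $N$, or the spectrum exactly at $W_c$. Scaling studies of those questions no longer need $W_c$ as a fitting parameter.
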